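\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\title{Ricci curvature, conjugate radius\\ and the compact rank-1 symmetric spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{propn}{Proposition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\conj}{\operatorname{conj}}
\newcommand{\inj}{\operatorname{inj}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\im}{\operatorname{im}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\pf}{\noindent{\bf Proof:} }
\newcommand{\eop}{\hfill$\Box$\medskip}
\begin{document}
\maketitle

\begin{abstract}
We prove that a complete simply connected Riemannian manifold of dimension
$d\geq 3$ with $\Ric\geq d+3k-4$ and conjugate radius at least $\pi/2$ is
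$k$-connected, unless it is isometric to a compact rank-1 symmetric space.
Every simply connected space of that kind occurs as an exception. No bound
on the sectional curvature is assumed. It follows that $\Ric\geq d-1$ and
conjugate radius at least $4\pi/5$ force the universal cover to be a
topological sphere. For $k=2$ we prove a theorem with no hypothesis on
conjugate points: a complete manifold with $\Ric\geq d+2$ and $\pi_2\neq 0$
has a closed geodesic shorter than $\pi$, unless it is the Fubini--Study
complex projective space.
\end{abstract}
\footnotetext{2020 Mathematics Subject Classification: 53C20, 53C22, 53C24, 53C35}

\section{Introduction}
Among complete manifolds of dimension $d$ with $\Ric\geq d-1$, the unit
sphere alone has the least first eigenvalue, by Lichnerowicz \cite{L} and
Obata \cite{Ob}. It alone has the greatest diameter, by Myers and Cheng
\cite{Ch}. The projective spaces play no part in either statement.

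Ranjan and Santhanam \cite{RS1} looked for a form of Obata's theorem in which
they do. They start from a function $u$ whose hessian has eigenvalues $-u$
and $-(u+1)/2$. They obtain an isometry with a projective space when the
metric is K\"ahler, or when the geodesics through the maximum of $u$ are
periodic. In \cite{RS2} they study a lower Ricci bound on manifolds all of
whose geodesics are closed, assuming equality in an eigenvalue estimate of
Ros \cite{Ros}. Other characterisations of the compact rank-1 symmetric
spaces rest on a lower bound for the sectional curvature
\cite{B1,GG,W}, or on the equality of injectivity radius and diameter, as in
the recent proof of the Blaschke conjecture \cite{OA}.

Here we show that these spaces are the extremal cases of a single comparison
theorem for the Ricci curvature. No function, complex structure or
periodicity is given in advance, and we use none of the results just
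mentioned.

We write $\conj$ and $\inj$ for the conjugate and injectivity radii. The
projective spaces $\C P^n$, $\mathbb{H}P^n$ and $\C aP^2$ are normalised by
$1\leq\sec\leq 4$, and we attach to them the numbers $k=2,4,8$. To the sphere
$S^d$ of curvature $4$ we attach $k=d$. Each of these spaces has
$\Ric=d+3k-4$, $\conj=\pi/2$ and $\pi_k\neq 0$.

\begin{theorem}
Let $(M,g)$ be a complete simply connected Riemannian manifold of dimension
$d\geq 3$, and let $2\leq k\leq d$ be an integer. Suppose that
\[
\Ric\geq d+3k-4\qquad\mbox{and}\qquad\conj\geq\frac{\pi}{2}.
\]
Then
\begin{enumerate}
\item $\inj\geq\pi/2$.
\item $M$ is $(k-1)$-connected.
\item If $\pi_k(M)\neq 0$, then $k=2$, $4$, $8$ or $d$, and $(M,g)$ is
isometric to the compact rank-1 symmetric space with these values of $d$ and
$k$.
\end{enumerate}
\end{theorem}

\begin{theorem}[Sphere theorem]
Let $(M,g)$ be complete and simply connected, of dimension $d\geq 4$, with
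\[
\Ric\geq d-1\qquad\mbox{and}\qquad\conj\geq\pi\sqrt{\frac{5d-8}{8d-8}}\,.
\]
Then $M$ is homeomorphic to $S^d$, or $(M,g)$ is homothetic to $\C P^2$,
$\mathbb{H}P^2$ or $\C aP^2$. In particular, $\conj\geq 4\pi/5$ implies that
$M$ is homeomorphic to $S^d$.
\end{theorem}

For $k=2$ the hypothesis on conjugate points can be dispensed with.

\begin{theorem}
Let $(M,g)$ be complete, of dimension $d\geq 3$, with $\Ric\geq d+2$. If $M$
is not $2$-connected, then either $M$ has a closed geodesic of length less
than $\pi$, or $(M,g)$ is isometric to $\C P^{d/2}$.
\end{theorem}

\begin{theorem}
Let $(M,g)$ be complete, of dimension $d\geq 3$, with $\Ric\geq d+2$ and with
no closed geodesic shorter than $\pi$.
\begin{enumerate}
\item If $g$ is K\"ahler, then $(M,g)$ is isometric to $\C P^{d/2}$.
\item If $d=4$ or $5$, then $M$ is homeomorphic to $S^d$ or isometric to
$\C P^2$.
\end{enumerate}
\end{theorem}

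The closest earlier work known to us is the following. Under the stronger
hypothesis $\sec\leq 4$, injectivity radius estimates and sphere theorems
from a lower Ricci bound go back to Hartman \cite{Ha}. The counting of
eigenvalues in lemma 1 below is of that kind. Without a bound on the
sectional curvature, $\Ric\geq d-1$ and almost maximal diameter do not force
a sphere \cite{An,Ot}. They do so if $\inj\geq\pi-\varepsilon(d)$, by
Berger's volume inequality \cite{B2} and the theorems of Perelman \cite{Pe}
and Cheeger--Colding \cite{CC}. That argument even gives a diffeomorphism,
but only for a small unspecified $\varepsilon(d)$. The constant of theorem 2
is explicit, stays below $4\pi/5$ in all dimensions, and is optimal for
$d=4,8,16$. The case $k=d$ of theorem 1 is a known consequence of Green's
inequality \cite{Gr}.

For closed geodesics under $\Ric\geq d-1$, Rotman \cite{Ro} gave a length
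bound linear in $d$, and Rademacher \cite{Ra} improved it to $d\pi$. When
$\pi_2\neq 0$ the usual index estimate gives $2\pi$. Theorem 3 replaces this
by the sharp value $\pi\sqrt{(d-1)/(d+2)}$ and identifies the extremal
metric.

The proofs have two parts. First we show that a geodesic of low index and
length at least $\pi$ has exactly the Jacobi equation of the model. Here we
borrow Green's averaging of the index form over short intervals \cite{Gr},
and a conformal change of parameter in the spirit of Hersch \cite{He}. Morse
theory supplies one such geodesic. Then a strong maximum principle on the
space of geodesics shows that all geodesics are of this kind. This step is
modelled on the use of the maximum principle by Eschenburg and Heintze
\cite{EH}.

\section{Preliminaries}
Throughout, $d\geq 3$, $m=d-1$ and $2\leq k\leq d$. The letters $C$ and $c_0$
denote positive constants which may change from line to line, and $\|\cdot\|$
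is the $L^2$ norm.

\subsection{Index forms}
A {\em system} of length $L$ is a continuous map $R$ from $[0,L]$ to the
symmetric $m\times m$ matrices, together with the form
\[
I(Y)=\int_0^L\big(|Y'|^2-\langle RY,Y\rangle\big)\,dt
\]
on $H^1$ fields $Y:[0,L]\to\R^m$ subject to a boundary condition. For a
{\em based} system the condition is $Y(0)=Y(L)=0$. For a {\em closed} system
with holonomy $P\in O(m)$ it is $Y(L)=PY(0)$. {\em Closed systems will only
be considered with $k=2$.} A geodesic segment gives a based system and a
closed geodesic gives a closed one, $R$ being the matrix of
$R(\cdot,\gamma')\gamma'$ in a parallel orthonormal normal frame.

Let $\lambda_1\leq\lambda_2\leq\cdots$ be the eigenvalues of $I$, and put
\[
\nu=\max(0,-\lambda_k),\qquad I_\nu=I+\nu\|\cdot\|^2 .
\]
Thus $I_\nu$ has index at most $k-1$.

A system is {\em admissible} if $L\geq\pi$, if $\tr R\geq m+3(k-1)$ and, in
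the based case, if $I\geq 0$ on the fields supported in any interval of
length $\pi/2$. It is {\em standard} if $L=\pi$ and $R$ is constant, equal to
$4$ on a subspace $V$ of dimension $k-1$ and to $1$ on $W=V^\perp$. In the
closed case we also require $P=1$ on $V$ and $P=-1$ on $W$. A standard system
has index $k-1$ and nullity $r$, where $r=m$ in the based case and $r=2m$ in
the closed case. Two systems are close if their lengths and holonomies are
close and their matrices are uniformly close after a linear change of
parameter.

\begin{propn}
\begin{enumerate}
\item An admissible system of index at most $k-1$ is standard.
\item Admissible systems close enough to a given standard system satisfy
$\lambda_{k-1+r}\leq C\nu$.
\end{enumerate}
\end{propn}

We treat the two boundary conditions separately.

\begin{lemma}
Proposition 1 holds for based systems.
\end{lemma}
\pf Assume first that $L=\pi$ and $\nu\leq 1/d$. For $0\leq s\leq\pi/2$ let
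$f_s(t)=\sin 2(t-s)$ on $[s,s+\pi/2]$, and $f_s=0$ elsewhere. On $[0,\pi]$ we
have the identity
\begin{equation}\label{win}
\sin^2t=\frac14\big(f_0(t)^2+f_{\pi/2}(t)^2\big)
+\frac32\int_0^{\pi/2}\sin 2s\;f_s(t)^2\,ds .
\end{equation}
Indeed, for $t\leq\pi/2$ the first term on the right is $\sin^2t\cos^2t$ and
the second is $\frac32\int_0^t\sin 2s\,\sin^22(t-s)\,ds=\sin^4t$. The other
half follows from the symmetry $t\mapsto\pi-t$. Put
\[
B_s=\int_0^\pi f_s^2\,(4-R)\,dt,\qquad
G=\frac2\pi\int_0^\pi\sin^2t\;(4-R)\,dt .
\]
For $x\in\R^m$,
\[
I(f_sx)=\langle B_sx,x\rangle,\qquad
I(\sin t\cdot x)=\frac\pi2\langle(G-3)x,x\rangle .
\]
Admissibility gives $B_s\geq 0$ and $\tr G\leq 3(d-k)$. By (\ref{win}),
\[
G\geq 0,\qquad B_0\leq 2\pi G,\qquad B_{\pi/2}\leq 2\pi G .
\]
Let $V$ be spanned by eigenvectors for the $k-1$ lowest eigenvalues of $G$,
and let $W=V^\perp$. By the min-max principle, the remaining $d-k$
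eigenvalues are at least $3-\nu$. The bound on the trace then gives
\begin{equation}\label{G}
0\leq G\leq m\nu\ \mbox{ on }V,\qquad 3-\nu\leq G\leq 3+m\nu\ \mbox{ on }W .
\end{equation}

So $I_\nu$ is negative definite on $\mathcal{S}=\sin t\cdot V$, which has
dimension $k-1$. Hence $I_\nu\geq 0$ on the $I_\nu$-orthogonal complement
$\cN$ of $\mathcal{S}$. This complement contains $\sin t\cdot W$. It also
contains a subspace $\mathcal{F}$ of $f_0V\oplus f_{\pi/2}V$ of dimension
$k-1$. By (\ref{G}), and because $f_0$ and $f_{\pi/2}$ have supports that do
not overlap, we have $I_\nu\leq C\nu\|\cdot\|^2$ on each of $\sin t\cdot W$
and $\mathcal{F}$.

Now let $Y=Y_1+Y_2+Y_3$ lie in
$\mathcal{S}\oplus(\sin t\cdot W)\oplus\mathcal{F}$. Then
\[
I(Y)\leq I_\nu(Y)\leq I_\nu(Y_2+Y_3)\leq 2I_\nu(Y_2)+2I_\nu(Y_3)
\leq C\nu\|Y\|^2 .
\]
The last step uses the linear independence of $\sin t$, $f_0$ and
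$f_{\pi/2}$. This space has dimension $k-1+m$, so (2) follows.

If the index is at most $k-1$, then $\nu=0$. By (\ref{G}) and (\ref{win}),
$I(f_sx)=0$ for all $s$ and all $x\in V$. Thus $f_sx$ minimises a nonnegative
form on its interval, and solves the Jacobi equation there. This says that
$Rx=4x$. For $y\in W$ the field $\sin t\cdot y$ is a null vector of the
nonnegative form $I|_{\cN}$. It is therefore $I$-orthogonal to $\cN$ as well
as to $\mathcal{S}$, so it is a Jacobi field and $Ry=y$. This proves (1).

Finally let $L>\pi$. Restriction to $[0,\pi]$ can only raise the eigenvalues,
so (2) persists. If the index were at most $k-1$, the restriction would be
standard. The Morse index theorem would then give index at least $k-1+m$ on
$[0,L]$, a contradiction. \eop

In the closed case there is no upper bound to help us, and the test fields
must be built with more care. By a {\em frame} we mean a linear isometric
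embedding $U:\R^m\to\R^N$. For linear maps we write $|U|^2=\tr U^TU$.

\begin{lemma}
Let $U_0,U_1$ be frames and let $b\in\R^m$ be a unit vector, with
$U_1b\in\im U_0$ and $U_1(b^\perp)\perp\im U_0$. Let $n$ be a unit vector
orthogonal to both images, and let $\theta\in[0,\pi]$ be the angle between
$U_0b$ and $U_1b$. Then there is a smooth path of frames $U(\varphi)$,
$0\leq\varphi\leq\pi/2$, from $U_0$ to $U_1$, with $|U'|^2\leq m+3$. The
inequality is strict if $\theta<\pi$. If $\theta=\pi$, the path is
\begin{equation}\label{path}
\begin{aligned}
U(\varphi)b&=\cos 2\varphi\;U_0b-\sin 2\varphi\;n,\\
U(\varphi)x&=\cos\varphi\;U_0x+\sin\varphi\;U_1x\qquad(x\perp b).
\end{aligned}
\end{equation}
If a sequence of data converges and $\theta\to\pi$, the paths converge
uniformly to (\ref{path}).
\end{lemma}
\pf Choose a rotation $O$ of $\R^m$ through the angle $\theta$, in a plane
containing $b$, such that $U_0Ob=U_1b$. Identify $\C^m$ isometrically with
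$\im U_0\oplus U_1(b^\perp)\oplus\R n$ by
\[x\mapsto U_0x\quad(x\in\R^m),\qquad iOx\mapsto U_1x\quad(x\perp b),\qquad
iOb\mapsto n .
\]
Then $U_0$ is the inclusion of $\R^m$, and $U_1$ is the restriction of the
unitary map $OD$, where $D=1$ on $b$ and $D=i$ on $b^\perp$. On the
complexified plane of rotation, $OD$ has determinant $i$ and trace
$(1+i)\cos\theta$. Its eigenvalues there are $e^{i(\pi/4\pm\beta)}$, where
\[
\cos\beta=\frac{\cos\theta}{\sqrt2},\qquad
\frac\pi4\leq\beta\leq\frac{3\pi}4 .
\]
On the orthogonal complement $OD=i$. Write $OD=e^{iH}$, where $H$ is
Hermitian with eigenvalues $\pi/4\pm\beta$ on the plane and $\pi/2$ on its
complement. Put $U(\varphi)=e^{2i\varphi H/\pi}|_{\R^m}$. Then
\[
|U'|^2=\frac{4}{\pi^2}\tr H^2=m-\frac32+\frac{8\beta^2}{\pi^2}\leq m+3,
\]
with equality only for $\theta=\pi$. In that case $H=\pi$ on $b$, and we
obtain (\ref{path}) for every choice of the plane. The last assertion
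follows, since $H$ depends continuously on $O$ and $b$, and the choices made
range over a compact set. \eop

\begin{lemma}
Proposition 1 holds for closed systems.
\end{lemma}
\pf Here $k=2$ and $\tr R\geq m+3$. Rescaling the interval to length $\pi$
multiplies $R$ and the eigenvalues by $(L/\pi)^2$. So it is enough to treat
$L=\pi$; note that for $L>\pi$ the rescaled system has $\tr R>m+3$ and cannot
be standard. Assume $\nu<3/m$.

{\em A hyperplane on which $I_\nu$ is nonnegative.} For an orthonormal basis
$e_i$ of $\R^m$ we have
$\sum_iI_\nu(\sin t\cdot e_i)\leq\frac\pi2(m\nu-3)<0$. So the equation
$Y''+(R-\nu)Y=0$ has a first conjugate point $\tau\in(0,\pi)$. Let $J\neq 0$
be a solution with $J(0)=J(\tau)=0$. Let $Y_0$ equal $J$ on $[0,\tau]$ and
$0$ on $[\tau,\pi]$. Then $I_\nu(Y_0)=0$ and
\begin{equation}\label{con}
I_\nu(Y_0,Z)=\langle J'(\tau),Z(\tau)\rangle-\langle J'(0),Z(0)\rangle .
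\end{equation}
Let $\cN$ be the hyperplane on which (\ref{con}) vanishes. We claim that
$I_\nu\geq 0$ on $\cN$. Suppose $Z\in\cN$ and $I_\nu(Z)<0$. Since the index
is at most one, $I_\nu\geq 0$ on the $I_\nu$-orthogonal complement of $Z$.
The null vector $Y_0$ lies in this complement. It is therefore orthogonal to
the complement, and also to $Z$. So (\ref{con}) vanishes identically, which
is false.

{\em A change of parameter.} Let $a$ and $b$ be the unit vectors along
$J'(0)$ and $J'(\tau)$, and let $\kappa=(|J'(\tau)|/|J'(0)|)^{1/2}$. Define
$\rho>0$ and $\varphi$, with $\varphi(0)=0$, by
\[
z(t)=\rho(t)e^{i\varphi(t)}
=\frac{\kappa\sin(\tau-t)+i\kappa^{-1}\sin t}{\sqrt{\sin\tau}} .
\]
Since $\mathrm{Im}(\bar zz')=1$, we have $\varphi'=\rho^{-2}$. Moreover
\[
\varphi(\tau)=\frac\pi2,\quad\varphi(\pi)=\pi,\quad\rho(\pi)=\rho(0),\quad
\rho(0)|J'(0)|=\rho(\tau)|J'(\tau)| .
\]
Put $A=(\kappa^2+\kappa^{-2})/(2\sin\tau)\geq 1$. Then
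$\int_0^\pi|z|^2=\int_0^\pi|z'|^2=\pi A$, that is,
\begin{equation}\label{rho}
\int_0^\pi\rho^2\,dt=\pi A,\qquad\int_0^\pi\rho'^2\,dt=\pi(A-1).
\end{equation}

{\em The test fields.} Write
$\R^{2m+1}=\R^m\oplus\R^{m-1}\oplus\R n_1\oplus\R n_2$, and let $\iota$ be
the inclusion of the first summand. Let $U(0)=\iota$ and
$U(\pi)=\iota P^{-1}$. Let $U(\pi/2)$ send $b$ to $\iota a$ and map
$b^\perp$ isometrically onto the second summand. By lemma 2, join $U(0)$ to
$U(\pi/2)$ using $n_1$, and join $U(\pi)$ to $U(\pi/2)$ using $n_2$. Running
the second path backwards, we get a path of frames on $[0,\pi]$ with
$|U'|^2\leq m+3$. For $\xi\in\R^{2m+1}$ put
\[
Z_\xi(t)=\rho(t)\,U(\varphi(t))^T\xi .
\]
Then $Z_\xi(\pi)=PZ_\xi(0)$, and $Z_\xi\in\cN$ by (\ref{con}). Sum over an
orthonormal basis $\xi_j$ and use (\ref{rho}):
\begin{align}
\sum_jI_\nu(Z_{\xi_j})
&=m\int_0^\pi\rho'^2\,dt+\int_0^\pi|U'|^2\,d\varphi
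-\int_0^\pi\rho^2(\tr R-m\nu)\,dt\nonumber\\
&\leq m\pi(A-1)+(m+3)\pi-(m+3-m\nu)\pi A\nonumber\\
&=3\pi-(3-m\nu)\pi A\;\leq\;\pi m\nu .\label{sum}
\end{align}

{\em Proof of (1).} Let $\nu=0$. The terms on the left of (\ref{sum}) are
nonnegative, so equality holds throughout. Thus $A=1$, $\tau=\pi/2$,
$\rho=1$ and $\varphi=t$. Both angles in lemma 2 equal $\pi$, which means
$b=-a$ and $Pa=a$. By (\ref{path}) the fields $Z_\xi$ span the same space as
\begin{equation}\label{list}
\begin{gathered}
\cos 2t\cdot a,\qquad f_0\,a,\qquad f_{\pi/2}\,a,\qquad\sin t\cdot x,\\
X_x(t)=\begin{cases}\cos t\cdot x,&t\leq\pi/2,\\
-\cos t\cdot Px,&t\geq\pi/2,\end{cases}
\end{gathered}
\end{equation}
where $x$ runs over $a^\perp$ and $f_0,f_{\pi/2}$ are as in lemma 1. Each
such field $Z$ is null for the nonnegative form $I|_{\cN}$, so $I(Z,\cdot)$
is a multiple of (\ref{con}). Hence $Z$ solves the Jacobi equation on both
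halves of the interval, and the jump of $Z'$ at $\pi/2$ is parallel to $a$.
The first fact gives $Ra=4a$ and $Rx=x$. The second, applied to $X_x$, gives
$Px=-x$. So the system is standard.

{\em Proof of (2).} Take any sequence of admissible systems tending to a
standard one. Then $\nu\to 0$, $\tau\to\pi/2$ and $\kappa\to 1$. Along a
subsequence, $a$ tends to a unit vector of $V$, $b$ tends to its negative,
and both angles tend to $\pi$. By lemma 2, along a further subsequence the
maps $\xi\mapsto Z_\xi$ converge to a map whose image is the span of
(\ref{list}). That span has dimension $2m+1$. It follows that
$\|Z_\xi\|\geq c_0|\xi|$ for all admissible systems near the standard one.
The quadratic form $\xi\mapsto I_\nu(Z_\xi)$ is nonnegative, and its trace is
at most $\pi m\nu$ by (\ref{sum}). Thus $I\leq C\nu\|\cdot\|^2$ on a space of
dimension $2m+1$, which proves (2). \eop

We shall apply proposition 1 in a finite-dimensional form. Fix
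$T\in(\pi/2,\pi)$. Consider a system close to a standard one and a point $t$
close to $T$. Let $\mathcal{J}$ be the space of fields which satisfy the
boundary condition and solve the Jacobi equation on $[0,t]$ and on $[t,L]$.
Such a field $J$ is determined by $J(t)$ in the based case, and by
$(J(0),J(t))$ in the closed case. Let $|J|$ be the Euclidean norm of these
values. Then $Q=I|_{\mathcal{J}}$ is a form on a Euclidean space of dimension
$r$. Let $\mu_1\leq\cdots\leq\mu_r$ be its eigenvalues.

\begin{lemma}
The index of the system is $k-1$ plus the index of $Q$. If the system is
admissible, then $\mu_r\leq C\max(0,-\mu_1)$.
\end{lemma}
\pf Let $\mathcal{H}_0$ consist of the fields vanishing at $0$, $t$ and $L$.
The domain of $I$ is the $I$-orthogonal sum $\mathcal{H}_0\oplus\mathcal{J}$.
For a standard system, $I|_{\mathcal{H}_0}$ is nondegenerate of index $k-1$,
and $Q=0$. So for nearby systems $Q$ is small, the statement about the index
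holds, and $I\geq c_0\|\cdot\|^2$ on a subspace
$\mathcal{H}_+\subset\mathcal{H}_0$ of codimension $k-1$. Also $|J|$ and
$\|J\|$ are uniformly comparable on $\mathcal{J}$.

Put $\mu=\max(0,-\mu_1)$. For $Z\in\mathcal{H}_+$ and $J\in\mathcal{J}$,
\[
I(Z+J)\geq c_0\|Z\|^2-C\mu\big(\|Z+J\|^2+\|Z\|^2\big)\geq-C\mu\|Z+J\|^2,
\]
since $\mu$ is small. Hence $\nu\leq C\mu$. Suppose $\mu_r>0$ and let $J_r$
be a corresponding eigenvector. Then $I\geq c_0\mu_r\|\cdot\|^2$ on
$\mathcal{H}_+\oplus\R J_r$, which has codimension $k+r-2$. Hence
$c_0\mu_r\leq\lambda_{k-1+r}\leq C\nu\leq C\mu$ by proposition 1. \eop

\subsection{Loop spaces}
Let $M$ be complete. In what follows it is compact, by Myers' theorem. We
work in one of two situations.
\begin{description}
\item[Based case.] $\cL=\Omega_p$ is the space of $H^1$ loops at a point $p$,
and $S=U_pM$. We assume $\Ric\geq d+3k-4$ and $\conj\geq\pi/2$.
\item[Closed case.] $\cL=\Lambda$ is the space of free $H^1$ loops, and
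$S=UM$. We assume $k=2$ and $\Ric\geq d+2$.
\end{description}
Let $E(c)=\int_0^1|c'|^2$ be the energy and let $\cL^-=\{E<\pi^2\}$. Call a
geodesic in $\cL$ standard if its system is standard. The standard geodesics
form a compact set $\cK$, which we identify with a subset of $S$ by taking
initial directions. Every geodesic in $\cL$ of length at least $\pi$ gives an
admissible system. So, by proposition 1,
\begin{equation}\label{crit}
\mbox{a critical point of $E$ with $E\geq\pi^2$ and index $\leq k-1$ lies in
$\cK$.}
\end{equation}
Homology is taken with integer coefficients.

\begin{propn}
We have $H_i(\cL,\cL^-)=0$ for $i<k-1$. If $H_{k-1}(\cL,\cL^-)\neq 0$, then
$\cK=S$.
\end{propn}
\pf {\em Step 1: generators.} For $c\in\cK$, take a $(k-1)$-disc centred at
$c$, tangent to a maximal negative subspace of the hessian of $E$, and
contained in $\cL^-$ except for its centre. It defines a class
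$[c]\in H_{k-1}(\cL,\cL^-)$. Up to sign this class depends only on $c$,
because the disc may be shrunk and the maximal negative subspaces form a
connected set. We show that these classes generate $H_{k-1}(\cL,\cL^-)$ and
that the lower groups vanish.

Let $z$ be a relative cycle of dimension $i\leq k-1$, supported in
$\{E<a-1\}$ with $a>\pi^2+2$. We may replace $\{E\leq a\}$ by the usual
finite-dimensional model of broken geodesics \cite{Mi,K}. It has the same
critical points, indices and homotopy types of sublevel sets.

Near $c\in\cK$ choose coordinates whose first $k-1$ axes span a maximal
negative subspace. There are a radius $\varepsilon$, a connected
neighbourhood $O_c$ of $c$ and a number $\eta>0$ with the following property.
On the coordinate $(k-1)$-disc of radius $\varepsilon$ about any point of
$O_c$, the hessian of $E$ is negative definite, and $E<\pi^2-2\eta$ on the
boundary. All these discs represent $\pm[c]$. Cover $\cK$ by finitely many
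$O_c$ and let $O$ be their union. A limit of critical points of index at most
$k-1$ again has index at most $k-1$. So by (\ref{crit}) we can decrease
$\eta$ until $O$ contains every critical point of index at most $k-1$ with
$\pi^2-2\eta\leq E\leq a$. We also arrange that $E<\pi^2-2\eta$ on
$\partial z$.

Take a Morse function $F$ with distinct critical values which is $C^2$-close
to $E$. Take regular values $a_0$ and $a_1$ of $F$ close to $\pi^2-\eta$ and
$a-\frac12$. If the approximation is good enough, then
$\{F\leq a_0\}\subset\cL^-$ and $z$ is a cycle of the pair
$(\{F\leq a_1\},\{F\leq a_0\})$. Moreover, each critical point of $F$ of
index at most $k-1$ between these levels lies in $O$. On the coordinate disc
about such a point, $F$ has negative definite hessian, and the boundary lies
in $\{F\leq a_0\}$. So the point has index exactly $k-1$, and the disc
represents the cell attached there. Thus the pair has no homology below
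dimension $k-1$, and its homology in dimension $k-1$ is generated by these
discs. This proves our claim.

\medskip
{\em Step 2: the length function.} Fix $0<\delta<\min(\inj,\pi/2)$ and put
$T=\pi-\delta$. Let $\cU=O'\times(T-\varepsilon',T+\varepsilon')$, where $O'$
is a small neighbourhood of $\cK$ in $S$ and $\varepsilon'$ is small. For
$(v,t)\in\cU$ let $c_{v,t}$ be the constant speed loop which follows
$\gamma_v$ up to time $t$ and returns to $\gamma_v(0)$ by the minimal
geodesic. Its length is
\[
\ell(v,t)=t+\dist(\gamma_v(t),\gamma_v(0)).
\]
On a standard geodesic the only conjugate point in $(0,\pi)$ is at $\pi/2$.
So if $\cU$ is small, $\ell$ is smooth, and $\gamma_v|_{[0,t]}$ is
nondegenerate of index $k-1$. We may then regard $\ell$ locally as a function
of $q=\gamma_v(t)$ in the based case, and of
$(p,q)=(\gamma_v(0),\gamma_v(t))$ in the closed case. Its gradient and
hessian will be taken on $M$ and on $M\times M$ respectively.

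Vary $c_{v,t}$ by exponentiating the fields $Y$ in a small ball of the
negative eigenspace of the index form of $\gamma_v|_{[0,t]}$, keeping the
returning segment fixed. This gives a $(k-1)$-disc $D(v,t)$ in $\cL$ which
depends continuously on $(v,t)$. On it $E\leq\ell(v,t)^2-c_0\|Y\|^2$. Having
fixed the radius of the ball, we shrink $\cU$ so that the boundaries of all
these discs lie in $\cL^-$. Then the class of $D(v,t)$ is locally constant on
$\cU$, up to sign. It equals $\pm[c]$ when $t=T$ and $v$ is the direction of
$c\in\cK$. It vanishes when $\ell(v,t)<\pi$, since the whole disc then lies
in $\cL^-$.

Suppose now that $H_{k-1}(\cL,\cL^-)\neq 0$. By step 1 some $[c]$ is not
zero. Let $\cU_0=O_0\times(T-\varepsilon',T+\varepsilon')$ be the
corresponding component of $\cU$. Then
\begin{equation}\label{min}
\ell\geq\pi\ \mbox{ on }\cU_0,\quad\mbox{with equality at some point.}
\end{equation}

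\medskip
{\em Step 3: a differential inequality.} Let $(v,t)\in\cU_0$. Write
$\gamma=\gamma_v$, $p=\gamma(0)$, $q=\gamma(t)$ and $e=\dist(q,p)$. Let
$\sigma:[0,e]\to M$ be the minimal geodesic from $q$ to $p$. By the first
variation formula, $\nabla_q\ell=\gamma'(t)-\sigma'(0)$. In the closed case
we also have $\nabla_p\ell=\sigma'(e)-\gamma'(0)$.

Prolong $\gamma$ to $[0,\ell]$ and put $p'=\gamma(\ell)$. The geodesics
$\sigma$ and $\gamma|_{[t,\ell]}$ have the same length and the same initial
point. So $\gamma'(\ell)$ is within $C|\nabla\ell|$ of $\sigma'(e)$ in $UM$,
and $\dist(p,p')\leq C|\nabla\ell|$. In the closed case, $\gamma'(\ell)$ is
then within $C|\nabla\ell|$ of $\gamma'(0)$. In that case choose an isometry
$T_pM\to T_{p'}M$ which takes $\gamma'(0)$ to $\gamma'(\ell)$ and is within
$C|\nabla\ell|$ of parallel translation along the minimal segment. We use it
as holonomy.

In both cases $\gamma|_{[0,\ell]}$ now defines a system close to a standard
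one, and it is admissible by (\ref{min}). Let $Q$ be its form from lemma 4,
with the break at $t$, extended by zero in the directions tangent to
$\gamma$. By the second variation formula, $Q$ is the hessian of the first
summand of $\ell$ plus the hessian of the distance function taken at $(q,p')$
instead of $(q,p)$. The distance function is smooth near these points, so
\[
|Q-\nabla^2\ell|\leq C|\nabla\ell| .
\]
Let $h_{\min}$ and $h_{\max}$ be the extreme eigenvalues of $\nabla^2\ell$.
Lemma 4 gives, locally uniformly on $\cU_0$,
\begin{equation}\label{pucci}
h_{\max}\leq C\big(\max(0,-h_{\min})+|\nabla\ell|\big).
\end{equation}

\medskip
{\em Step 4: the maximum principle.} We may take $C\geq 1$ in (\ref{pucci}).
At each point let $\alpha$ be the symmetric endomorphism which equals $1$ on
the nonnegative eigenspaces of $\nabla^2\ell$ and $2dC$ on the negative ones.
There are at most $2d$ eigenvalues, so (\ref{pucci}) gives
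\[
\tr(\alpha\,\nabla^2\ell)\leq 2dC\,|\nabla\ell| .
\]
Thus $\ell$ is a supersolution of a linear equation without a zeroth order
term, which is locally uniformly elliptic and has locally bounded
coefficients. Hopf's strong maximum principle requires no continuity of the
coefficients \cite[Theorem 3.5]{GT}. With (\ref{min}) it gives
$\ell\equiv\pi$ on $\cU_0$.

So $\nabla\ell=0$ on $\cU_0$, and each $c_{v,t}$ is a geodesic in $\cL$ of
length $\pi$. Also $Q=\nabla^2\ell=0$, so this geodesic has index $k-1$ by
lemma 4. By (\ref{crit}), $O_0\subset\cK$. The closure of $O_0$ then lies in
$\cK\subset O'$. Since $O_0$ is a component of $O'$, it is both open and
closed in the connected manifold $S$. Hence $\cK=S$. \eop

\begin{lemma}
Let $M$ be complete and simply connected. Suppose that every geodesic segment
of length $\pi$ gives a standard based system. Then $k=2$, $4$, $8$ or $d$,
and $M$ is the corresponding compact rank-1 symmetric space.
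\end{lemma}
\pf We have $(\nabla_vR)(\cdot,v)v=0$ for every $v$. By Cartan's criterion
\cite[Chapter 2]{Be}, $M$ is locally symmetric, and hence symmetric. Its
sectional curvature is positive, so it is compact of rank one. The dimension
and the eigenvalues of $R(\cdot,v)v$ determine which space it is. \eop

\section{Proof of theorem 1}
\noindent{\bf Proof of 1(1):} Since $\Ric\geq d+2$, we can apply the closed
case of proposition 2. If $H_1(\Lambda,\Lambda^-)\neq 0$, then $M$ is
$\C P^{d/2}$ by lemma 5, and $\inj=\pi/2$. So suppose that
$H_1(\Lambda,\Lambda^-)=0$. Since $M$ is simply connected, $\Lambda$ is
connected. The homology sequence of the pair shows that $\Lambda^-$ is
connected.

We now use Klingenberg's lifting argument \cite{K}. A loop $c\in\Lambda^-$
has length less than $\pi$. So it can be cut into two arcs issuing from
$p=c(0)$, each of length less than $\pi/2$. Since $\conj\geq\pi/2$, the map
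$\exp_p$ is a local diffeomorphism on the open ball of radius $\pi/2$. By the
Gauss lemma both arcs lift to this ball, starting from the origin. The
condition that the two lifts end at the same point is open and closed, both
in the cutting point and in $c$. It holds for constant loops, and therefore
for all $c\in\Lambda^-$.

It fails for a nonconstant geodesic loop. The lifts of the two halves of such
a loop are radial segments, and these are distinct because a geodesic cannot
retrace itself. Hence $M$ has no geodesic loop shorter than $\pi$. The
injectivity radius is the smaller of $\conj$ and half the length of a
shortest geodesic loop, so $\inj\geq\pi/2$.

\medskip
\noindent{\bf Proof of 1(2):} Let $p\in M$. By 1(1), the constant loop is the
only critical point of $E$ in $\Omega_p^-$. So $\Omega_p^-$ has the homology
of a point, and $H_i(\Omega_p,\Omega_p^-)=\widetilde H_i(\Omega_p)$. By the
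based case of proposition 2, this group vanishes for $i<k-1$. Since
$\pi_i(\Omega_p)=\pi_{i+1}(M)$ and $\pi_1(\Omega_p)$ is abelian, the Hurewicz
theorem shows that $M$ is $(k-1)$-connected and that
\[
H_{k-1}(\Omega_p,\Omega_p^-)\cong\pi_k(M).
\]

\noindent{\bf Proof of 1(3):} If $\pi_k(M)\neq 0$, the last isomorphism and
proposition 2 show that every geodesic from $p$ is a standard loop on
$[0,\pi]$. This holds for every $p$, so lemma 5 applies. \eop

\section{Proof of theorem 2}
Multiply all lengths by $\frac12\sqrt{(8d-8)/(5d-8)}$. The new metric has
\[
\conj\geq\frac\pi2,\qquad\Ric\geq\frac{5d-8}{2}=d+3\cdot\frac d2-4 .
\]
So theorem 1 applies with $k=\lfloor d/2\rfloor$, which is at least $2$.

If $M$ is $k$-connected, it is a homotopy sphere by Poincar\'e duality. It is
then homeomorphic to $S^d$ by the theorems of Smale \cite{Sm} and Freedman
\cite{F}. Otherwise $M$ is a projective space with $\Ric=d+3k-4$. This forces
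$d=2k$, so $M$ is one of the three projective planes. Each of them satisfies
both hypotheses with equality. The last assertion of the theorem follows from
$(5d-8)/(8d-8)<5/8<16/25$. \eop

\section{Proof of theorem 3}
If $\pi_1(M)\neq 0$, a shortest noncontractible loop is a closed geodesic of
index $0$. Standard closed geodesics have index $1$, so by (\ref{crit}) its
length is less than $\pi$.

Now let $M$ be simply connected with $\pi_2(M)\neq 0$, and suppose that it
has no closed geodesic shorter than $\pi$. Then the inclusion of the constant
loops, $M\to\Lambda^-$, is a homotopy equivalence \cite{K}. The evaluation
fibration $\Lambda\to M$ has a section, so $\pi_1(\Lambda)\cong\pi_2(M)$.
Therefore
\[
H_1(\Lambda,\Lambda^-)\cong H_1(\Lambda,M)\cong H_1(\Lambda)\cong\pi_2(M)
\neq 0 .
\]
By the closed case of proposition 2, every geodesic of $M$ is a standard
closed geodesic. By lemma 5 with $k=2$, $M$ is isometric to $\C P^{d/2}$.
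\eop

\section{Proof of theorem 4}
The manifold is compact. If it is K\"ahler then $H^2(M;\R)\neq 0$, so it is
not $2$-connected, and theorem 3 gives (1).

Let $d=4$ or $5$. By theorem 3, $M$ is either $\C P^2$ or $2$-connected. In
the second case it is a homotopy sphere by Poincar\'e duality, and so it is
homeomorphic to $S^d$ by \cite{Sm,F}. \eop

\noindent{\bf Concluding Remarks:}
\begin{enumerate}
\item The based case of proposition 2 uses the curvature hypotheses only
along geodesics issuing from $p$. When $\cK=U_pM$ and $p$ carries no geodesic
loop shorter than $\pi$, put $u=\cos(2\dist(p,\cdot))$. On the open ball of
radius $\pi/2$ about $p$, the hessian of $u$ has eigenvalues $-4u$ and
$-2(u+1)$. After doubling lengths, this is the condition that Ranjan and
Santhanam assume in \cite{RS1}. Here it appears as the equality case of an
inequality, together with the radial curvatures.
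\item Theorem 2 identifies $M$ only up to homeomorphism. We do not know
whether its constant is optimal when $d\neq 4,8,16$.
\item We have not proved an analogue of theorem 3 for $k=4$ or $8$, and an
index estimate on a single geodesic cannot give one. For example, the closed
system of length $\pi$ with $R=\mathrm{diag}(16,1,\ldots,1)$ and
$P=\mathrm{diag}(1,-1,\ldots,-1)$ has index $3$. Its trace is $m+15$, whereas
the Ricci curvature of $\mathbb{H}P^n$ is $m+9$.
\end{enumerate}

\noindent{\bf Question:} Suppose that $\Ric\geq d+8$, that $\pi_4(M)\neq 0$,
and that no closed geodesic of $M$ is shorter than $\pi$. Must $M$ be
isometric to $\mathbb{H}P^{d/4}$, where $\mathbb{H}P^1$ means $S^4$ with
curvature $4$?

\end{document}
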